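\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{nota}[thm]{Notation}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\MF}{\mathcal{F}}
\newcommand{\MG}{\mathcal{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ev}{\operatorname{ev}}

\title[Minimal rational curves and projective spaces]{Minimal rational curves and projective spaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a normal projective variety of dimension $n$ over an algebraically closed field of positive characteristic. Assume that a family of minimal rational curves joins two general points of $X$. We prove that $X$ is universally homeomorphic to a finite quotient of $\PP^n$, the curves being the images of lines. If $X$ is smooth or the family is proper, then $X$ is universally homeomorphic to $\PP^n$ itself. This is the positive-characteristic form of the main theorem of Cho, Miyaoka and Shepherd-Barron. It requires no hypothesis on the characteristic, on separability, or on the canonical divisor.
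\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Smooth Fano threefolds in positive characteristic are now well understood (see \cite{Tan23}, \cite{KT25}, \cite{KT26}). One difficulty in their classification is that a covering family of rational curves may have an inseparable evaluation map. In \cite[Section 5]{Tan23}, this is handled for lines by arguments special to threefolds. In higher dimensions the difficulty is serious, since a smooth Fano fourfold may have no free rational curve at all \cite{WW26}.

In characteristic zero, the study of higher-dimensional Fano varieties by rational curves rests on the theorem of Cho, Miyaoka and Shepherd-Barron \cite{CMSB02}: a normal projective variety is $\PP^n$ if a proper family of rational curves joins two general points. If only the members through a general point form a proper family, then one obtains a finite quotient of $\PP^n$. We establish the corresponding theorem in positive characteristic.

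A \emph{family} of rational curves is an irreducible component of the space of rational curves. It is \emph{unsplit} if it is proper, \emph{minimal} if its members through a general point form a non-empty proper family, and \emph{doubly dominant} if its members join two general points (Definition \ref{d-family}).

\begin{thm}[Theorem \ref{t-main}]\label{intro-main}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let $X$ be a normal projective variety over $k$ of dimension $n$, and let $M$ be a minimal doubly dominant family of rational curves on $X$. Then the following hold.
\begin{enumerate}
\item There exist a finite subgroup $G\subset \mathrm{PGL}_{n+1}(k)$, acting freely in codimension one, and a finite universal homeomorphism $\PP^n/G\to X$ such that the composite $\varphi:\PP^n\to X$ maps a general line birationally onto a general member of $M$.
\item If $X$ is smooth or $M$ is unsplit, then $G$ is trivial.
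\end{enumerate}
\end{thm}

The homeomorphism cannot be replaced by an isomorphism. For every $p$ and every $n\geq 2$, there are normal varieties with an unsplit doubly dominant family on which $K_X$ has positive degree (Example \ref{e-example}). The next theorem describes how the canonical divisor detects inseparability.

\begin{thm}[Theorem \ref{t-numerical}]\label{intro-numerical}
In the situation of Theorem \ref{intro-main}, a general member $\ell$ of $M$ lies in the smooth locus of $X$, and
\[
-K_X\cdot \ell=n+1-(p-1)\delta\qquad\text{for some integer }\delta\geq 0.
\]
Moreover, $\varphi:\PP^n\to X$ is an isomorphism if $\delta=0$ and one of the following holds.
\begin{enumerate}
\item[(a)] $M$ is unsplit.
\item[(b)] $X$ is smooth and $p\nmid n+1$.
\item[(c)] $X$ is smooth and separably rationally connected.
\end{enumerate}
\end{thm}

\begin{cor}[Subsection \ref{ss-applications}]\label{intro-cor}
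Let $X$ be a smooth projective variety over $k$ of dimension $n$.
\begin{enumerate}
\item Assume that $X$ is uniruled and $-K_X\cdot C\geq n+1$ for every rational curve $C$ through a general point. Then there is a finite universal homeomorphism $\varphi:\PP^n\to X$ with $\varphi^*K_X\sim K_{\PP^n}$. It is an isomorphism if $p\nmid n+1$ or $X$ is separably rationally connected.
\item If $X$ is Fano, $p>n+1$, and $X$ has a minimal doubly dominant family, then $X\simeq\PP^n$.
\item If $X$ has a $K_X$-negative extremal ray of length at least $n+1$, then $X\simeq \PP^n$.
\end{enumerate}
\end{cor}

Assertion (3) contains the Mori--Mukai conjecture, whose validity in positive characteristic is asked in \cite{Mur19}. The closest earlier results in positive characteristic assume some positivity beyond the degrees of rational curves. Kachi and Koll\'ar \cite{KK00} assume either $-K_X\equiv(n+1)H$ for an ample Cartier divisor $H$ or, in addition to the bound on the degrees, $(-K_X)^n\geq (n+1)^n$. Murayama \cite{Mur19} and Zhuang \cite{Zhu17} assume that a Seshadri constant of $-K_X$ is large. For later developments in characteristic zero, see \cite{Keb02} and \cite{FJLR26}.

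Since Theorem \ref{intro-main} does not involve $K_X$, it also applies to fibres of contractions, which may be non-reduced or non-normal (Corollary \ref{c-fibres}). We do not know whether $\varphi$ is always an isomorphism in Corollary \ref{intro-cor}(1) when $p\mid n+1$.

\subsection{Description of the proof}

\textbf{Theorem \ref{intro-main}}:
The first step is to remove inseparability (Section \ref{s-covers}). If the curves are tangent to a proper foliation, then they lift to a purely inseparable cover. This increases a volume which is bounded by $1$, so the process stops at some cover $Y$. We then show that a general member $\ell$ on $Y$ satisfies
\[
\ell^*T_Y\simeq\MO(2)\oplus\MO(1)^{\oplus (n-1)}.
\]

The second step is to identify $Y$ (Section \ref{s-tangent}). The proofs in characteristic zero rely on Kebekus' results on singular rational curves, which are not available here. Instead, we consider the $n$-dimensional variety $V$ of members meeting $\ell$. The summands $\MO(1)$ give a nef divisor $L$ on a blowup of $V$, and this blowup is covered by $L$-trivial surfaces. The resulting vanishing of an intersection number says that the space of members through a general point has degree one. It is therefore $\PP^{n-1}$, and the cone over it is the required $\PP^n$.

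\medskip

\textbf{Theorem \ref{intro-numerical}}:
We factor the inseparable part of $\varphi$ into quotients by foliations. If $\delta=0$, then the first foliation is trivial on a general line. By studying its jumping lines, we find a line on which $\varphi$ is inseparable.

\begin{rem}
Inseparable morphisms defined by foliations were used to improve rational curves by Shen \cite{She10}. Our use of the second fundamental form of the canonical connection follows an idea of Mehta and Ramanathan \cite{MR83}. The passage from the tangent map to $\PP^n$ goes back to Mori \cite{Mor79}.
\end{rem}

\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item The base field $k$ is algebraically closed of characteristic $p>0$. Varieties and curves are integral. We assume $n\geq 2$, the case $n=1$ being trivial.
\item $K(X)$ is the function field of a variety $X$, and $X_{\rm sm}$ is its smooth locus. The absolute Frobenius morphism is denoted by $F$.
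\item The stacks $\overline{\mathcal M}_{0,m}(X)$ of stable maps of a fixed degree are proper, with finite diagonal and projective coarse space \cite{AO01}.
\item $R(X)\subset\overline{\mathcal M}_{0,0}(X)$ is the open locus of maps $\ell:\PP^1\to X$ which are birational onto their images. These have trivial automorphism group schemes, so $R(X)$ is a quasi-projective scheme in each degree. We sometimes identify $\ell$ with its image.
\item If $\ell\subset X_{\rm sm}$, then every component of $R(X)$ through $[\ell]$ has dimension at least $-K_X\cdot\ell+\dim X-3$. If $H^1(\ell^*T_X)=0$, then $R(X)$ is smooth of this dimension at $[\ell]$ \cite[Chapter II]{Kol96}.
\end{enumerate}

\subsection{Families of rational curves}

\begin{dfn}\label{d-family}
Let $X$ be a normal projective variety of dimension $n$. A \emph{family} on $X$ is an irreducible component $M$ of $R(X)$ with its reduced structure. Let $\pi:U\to M$ be the universal $\PP^1$-fibration and let $\ev:U\to X$ be the evaluation map. Set $U_x:=\ev^{-1}(x)$ and $\psi:=\omega_{U/M}$.
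\begin{enumerate}
\item $M$ is \emph{unsplit} if it is proper.
\item $M$ is \emph{minimal} if $\ev$ is proper and surjective over a dense open subset $X^\circ\subset X$.
\item $M$ is \emph{doubly dominant} if $U\times_MU\to X\times X$ is dominant.
\end{enumerate}
We always denote by $H$ an ample $\Q$-Cartier $\Q$-divisor of degree $1$ on the members of $M$.
\end{dfn}

Over $X_{\rm sm}$, the differential of $\ev$ along the fibres of $\pi$ gives the \emph{tangent map} $\psi^{-1}\to\ev^*T_X$. By the valuative criterion of properness, a family with dominant $\ev$ is minimal if and only if the following holds for some dense open subset $X^\circ$.
\begin{enumerate}
\item[$(\star)$] Every stable map in the closure of $M$ whose image meets $X^\circ$ belongs to $M$.
\end{enumerate}

\begin{lem}\label{l-ruled}
Let $M$ be a family and let $T\to M$ be a morphism from a smooth projective curve. For distinct sections $s_1,s_2$ of the ruled surface $T\times_MU\to T$, we have
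\[
\psi\cdot s_1=H\cdot s_2-H\cdot s_1-s_1\cdot s_2.
\]
\end{lem}

\begin{proof}
The class $H-s_1$ is numerically a multiple of a fibre, so $(H-s_1)\cdot s_1=(H-s_1)\cdot s_2$. Now use $s_1^2=-\psi\cdot s_1$.
\end{proof}

\begin{lem}\label{l-cone}
Let $M$ be a family and let $x\in X$ be a point such that $U_x$ is proper. Let $P$ be an irreducible component of $U_x$. Set $\Sigma_P:=P\times_MU$, and let $\Delta\subset\Sigma_P$ be the tautological section, which is contracted to $x$. Then the following hold.
\begin{enumerate}
\item The evaluation map $\Sigma_P\setminus\Delta\to X$ is quasi-finite. In particular, $\Sigma_P\to X$ is finite over $X\setminus\{x\}$, and $\dim P\leq n-1$.
\item $\psi|_P$ is ample.
\end{enumerate}
\end{lem}

\begin{proof}
A contracted curve not contained in $\Delta$ would give a non-constant morphism $T\to M$ and distinct contracted sections $s_1,s_2$. The ruled surface is generically finite over its image, so $\psi\cdot s_1=-s_1^2>0$. This contradicts Lemma \ref{l-ruled} and proves (1).

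On $\Sigma_P$, the pullback of $H$ is numerically equivalent to the sum of $\Delta$ and the pullback of $\psi|_P$, since both classes have degree $1$ on the fibres and are trivial on $\Delta$. Let $B\subset \Sigma_P$ be the inverse image of a member of $|mH|$ which misses $x$. Then $B$ is disjoint from $\Delta$, finite over $X$, and finite and surjective over $P$. The pullback of $\psi|_P$ to $B$ is thus ample, which proves (2).
\end{proof}

\begin{lem}\label{l-basic}
Let $M$ be a minimal doubly dominant family on $X$. Then the following hold.
\begin{enumerate}
\item $\dim M=2n-2$. For $x\in X^\circ$, every component $P$ of $U_x$ has dimension $n-1$, and $\Sigma_P\to X$ is surjective.
\item A general member of $M$ misses any given closed subset of codimension at least two.
\item $H^n\leq 1$.
\end{enumerate}
\end{lem}

\begin{proof}
By double dominance and Lemma \ref{l-cone}(1), a general fibre of $\ev$ has dimension $n-1$. As $U$ is irreducible, (1) follows.

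Let $Z$ be closed of codimension at least two, and take $x\in X^\circ\setminus Z$. The inverse image of $Z$ in $\Sigma_P$ has dimension at most $n-2$, so it does not dominate $P$. This gives (2).

Fix a smooth point $x\in X^\circ$. A section of $mH$ of multiplicity greater than $m$ at $x$ vanishes on every member through $x$, and hence is zero by (1). Therefore $h^0(X,mH)\leq\binom{m+n}{n}$, which gives (3).
\end{proof}

\subsection{Foliations}

A \emph{foliation} on a normal variety $X$ is a saturated subsheaf $\MF\subset T_X$ closed under Lie brackets and $p$-th powers. It is \emph{proper} if $\MF\neq T_X$. We use the following facts from \cite{Eke87}. The field of constants $K(X)^{\MF}$ contains $K(X)^p$ and has index $p^{\operatorname{rank}\MF}$ in $K(X)$. It defines a finite purely inseparable morphism $q:X\to X/\MF$ to a normal variety. Where $X$ is smooth and $\MF$ is a subbundle, $X/\MF$ is smooth and there is an exact sequence
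\begin{equation}\label{e-foliation}
0\to\MF\to T_X\to q^*T_{X/\MF}\to F^*\MF\to 0.
\end{equation}

\section{Inseparable covers}\label{s-covers}

The goal of this section is to replace $X$ by a purely inseparable cover on which a general member of the family has the same normal bundle as a line in $\PP^n$.

\subsection{Lifting the family}

\begin{lem}\label{l-lift}
Let $M$ be a minimal doubly dominant family on a normal projective variety $X$. Assume that its general member is tangent to a proper foliation $\MG$. Then there exist a finite purely inseparable morphism $g:X'\to X$ of degree at least $p$ from a normal variety, and a minimal doubly dominant family $M'$ on $X'$, such that $g$ maps a general member of $M'$ birationally onto a general member of $M$.
\end{lem}

\begin{proof}
Let $X'$ be the normalisation of $X$ in $K':=(K(X)^{\MG})^{1/p}\supsetneq K(X)$. Let $\Omega$ be the algebraic closure of $K(M)$. The geometric generic member $\PP^1_\Omega\to X$ gives an embedding $K(X)\subset\Omega(t)$. By the tangency assumption, $d/dt$ annihilates $K(X)^{\MG}$. Hence $K(X)^{\MG}\subset\Omega(t)^p$, that is, $K'\subset\Omega(t)$. The generic member therefore lifts to $X'$.

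Let $M'$ be a component of $R(X')$ containing this lift. Composition with $g$ maps a dense open subset of $M'$ to $R(X)$. Its image contains the generic point of the component $M$, so it is a dense subset of $M$. As $g$ is a homeomorphism, $M'$ is doubly dominant.

Take a stable map in the closure of $M'$ which meets $g^{-1}(X^\circ)$. Since $g$ is finite, its composite with $g$ is stable. This composite lies in $M$ by $(\star)$, so the original map is birational from $\PP^1$. Thus $M'$ is minimal.
\end{proof}

\begin{prop}\label{p-cover}
Let $M$ be a minimal doubly dominant family on a normal projective variety $X$. Then there exist a finite purely inseparable morphism $Y\to X$ from a normal variety, and a minimal doubly dominant family on $Y$, whose general member maps birationally onto a general member of $M$ and is tangent to no proper foliation.
\end{prop}

\begin{proof}
In Lemma \ref{l-lift}, $g^*H$ has degree $1$ on the members of $M'$, and $(g^*H)^n\geq pH^n$. By Lemma \ref{l-basic}(3), the lemma can be applied only finitely many times.
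\end{proof}

\subsection{The normal bundle}

\begin{prop}\label{p-standard}
Let $M$ be a minimal doubly dominant family on a normal projective variety $Y$ of dimension $n$. Assume that its general member $\ell$ is tangent to no proper foliation. Then
\[
\ell^*T_Y\simeq\MO(2)\oplus\MO(1)^{\oplus(n-1)}.
\]
In particular, $\ell:\PP^1\to Y_{\rm sm}$ is unramified with normal bundle $\MO(1)^{\oplus(n-1)}$.
\end{prop}

\begin{proof}
We work on $Y_{\rm sm}$. By Lemma \ref{l-basic}(2), a torsion-free coherent sheaf is locally free along a general member. We call the sheaf \emph{positive} if its pullback by a general member is ample or zero. Positivity is preserved by $F^*$, tensor products and extensions. The saturated image of a positive sheaf in a torsion-free sheaf is positive.

Set $T_r:=(F^r)^*T_Y$ and $K:=K(Y)$. We identify a saturated subsheaf $E\subset T_r$ with $F^*E\subset T_{r+1}$. With this convention, such subsheaves correspond to the subspaces of $T_{Y}\otimes K^{\rm perf}$, where $K^{\rm perf}$ is the perfect closure of $K$.

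The tangent vectors at the $\overline K$-points of the generic fibre of $\ev$ span a subspace of $T_Y\otimes\overline K$. This subspace is stable under $\operatorname{Aut}(\overline K/K)$, and hence is defined over $K^{\rm perf}$. Let $D\subset T_s$ be the corresponding subsheaf. Over the locus where $D$ is a subbundle, the $s$-th Frobenius pullback of the tangent map factors as $\psi^{-p^s}\to\ev^*D$.

\setcounter{step}{0}
\begin{step}\label{s-D}
$D$ is positive.
\end{step}

Take a general member $\ell$ and a general point $t\in\PP^1$, and set $x:=\ell(t)$. Let $\ell^*D\to A$ be an invertible quotient. We must show that $\deg A>0$.

By the definition of $D$, there is a point $u\in U_x$ whose tangent vector has non-zero image in $A\otimes k(t)$. Every component of $U_x$ has positive dimension, so we may assume that the corresponding member is not $\ell$. On this member, choose a point $y\in Y^\circ\setminus\ell$.

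For a suitable component $P$ of $U_y$, the point $u$ defines a point of $\Sigma_P$ over $x$. The morphism $\Sigma_P\to Y$ is finite and surjective over the normal variety $Y\setminus\{y\}$, so it is universally open there. Hence $\PP^1\times_Y\Sigma_P$ contains a complete curve through $(t,u)$ which dominates $\PP^1$. Let $T$ be its normalisation.

The ruled surface over $T$ has a section $s_1$ mapping onto $\ell$ and a disjoint section $s_2$ contracted to $y$. By Lemma \ref{l-ruled}, we have $\psi\cdot s_1=-H\cdot s_1<0$. The composite $\psi^{-p^s}|_{s_1}\to D|_T\to A|_T$ is non-zero by the choice of $u$. Therefore $\deg A>0$.

\begin{step}\label{s-T}
$T_Y$ is positive.
\end{step}

A sum of positive subspaces of $T_Y\otimes K^{\rm perf}$ is positive, so there is a largest one, $E$. It contains $D$ by Step \ref{s-D}. Let $r\geq 0$ be the least integer such that $E$ comes from $T_r$. As positivity is preserved by extensions, no Frobenius pullback of $T_r/E$ receives a non-zero map from a positive sheaf. Suppose that $E\neq T_r$.

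Assume $r=0$. The Lie bracket induces an $\MO_Y$-linear map $E\otimes E\to T_Y/E$, which must vanish. The $p$-th power then induces an $\MO_Y$-linear map $F^*E\to T_Y/E$, which must also vanish. Thus $E$ is a proper foliation containing $D$. A general member is tangent to it, contrary to our assumption.

Assume $r\geq 1$. Let $\nabla$ be the canonical connection on $T_r=F^*T_{r-1}$, and consider its second fundamental form
\[
T_Y\otimes E\to T_r/E,\qquad \xi\otimes a\mapsto\nabla_\xi a \bmod E.
\]
It is non-zero by Cartier descent and the minimality of $r$. Hence $\MG:=\{\xi\in T_Y\mid\nabla_\xi E\subset E\}$ is a saturated subsheaf different from $T_Y$. It is a foliation, because the curvature and the $p$-curvature of $\nabla$ vanish. Pulling the form back by $F^s$ and restricting to $D$ gives a map
\[
D\otimes (F^s)^*E\to (F^s)^*(T_r/E).
\]
Its source is positive, so it is zero. Hence $D\subset(F^s)^*\MG$, and a general member is tangent to $\MG$. This is again a contradiction, which proves Step \ref{s-T}.

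\medskip

Since $\ell^*T_Y$ is ample, we have $2n-2=\dim M=\deg\ell^*T_Y+n-3$. Thus $\ell^*T_Y$ is a sum of $n$ ample line bundles of total degree $n+1$, as claimed. The non-zero map $d\ell:\MO(2)\to\ell^*T_Y$ is then an isomorphism onto the summand $\MO(2)$.
\end{proof}

\section{Construction of the projective space}\label{s-tangent}

In this section, we prove Theorem \ref{intro-main}. The essential part is Proposition \ref{p-tangent}.

\begin{nota}\label{n-standard}
Let $M$ be a minimal doubly dominant family on a normal projective variety $Y$ of dimension $n$. Fix a general member $\ell:\PP^1\to Y_{\rm sm}$. Assume that it is unramified with normal bundle $N\simeq\MO(1)^{\oplus(n-1)}$.
\end{nota}

\subsection{The tangent map}

\begin{prop}\label{p-tangent}
We use Notation \ref{n-standard}. For general $t\in\PP^1$, set $x:=\ell(t)$, and let $P$ be the component of $U_x$ containing $(\ell,t)$. Then the tangent map $\psi^{-1}|_P\to T_xY\otimes\MO_P$ vanishes nowhere and defines an isomorphism $P\simeq\PP^{n-1}$.
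\end{prop}

\begin{proof}
\setcounter{step}{0}
\begin{step}\label{s-V}
We construct a projective variety $V$ over $\PP^1$ and a divisor $L$ on it.
\end{step}

The projection $\PP^1\times_YU\to\PP^1$ has a section $\rho$, which sends $t$ to the curve $\ell$ marked at $t$. As $H^1(\ell^*T_Y(-1))=0$, the projection is smooth of relative dimension $n-1$ along $\rho$. Its relative tangent space at $\rho(t)$ is $H^0(N(-t))$. Let $V_0$ be the irreducible component containing $\rho$. We write $\Phi$ for the pullback of $\MO_{\PP^1}(1)$.

Composing the tangent map with $\ell^*T_Y\to N$, we obtain a section
\[
z=(z_1,\dots,z_{n-1})\quad\text{of}\quad(\psi\otimes\Phi)^{\oplus(n-1)},
\]
which vanishes on $\rho$. Its derivative along the fibre at $\rho(t)$ is the evaluation map $H^0(N(-t))\to N(-t)\otimes k(t)$, which is bijective. Hence the zero scheme of $z$ coincides with $\rho$ in a neighbourhood of $\rho$.

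Both $\psi$ and $z$ are defined on the closure of $V_0$ in the proper stack $\PP^1\times_Y\overline{\mathcal M}_{0,1}(Y)$. By \cite[Theorem 2.7]{EHKV01} and Chow's lemma, there is a generically finite surjection onto this closure from a normal projective variety $V$ of dimension $n$. The inverse image of $\rho$ is open and closed in the zero scheme of $z$ on $V$. After a blowup, we may assume that it is an effective Cartier divisor $E$. The zero scheme of $z$ is then a disjoint union $E\sqcup Z$. Set
\[
L:=\psi+\Phi-E.
\]

\begin{step}\label{s-nef}
$L$ is nef.
\end{step}

The $z_i$ give sections of $L$ whose common zero locus is $Z$. As $Z\cap E=\emptyset$, it is enough to show that $(\psi+\Phi)\cdot T\geq 0$ for the normalisation $T$ of any curve in $Z$. Over $T$, we have a family of stable maps with a marked section $s_1$. This section lies in the smooth locus of the family, and its conormal bundle is $\psi|_T$.

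Assume that $T$ lies over a point of $\PP^1$, so that $\Phi\cdot T=0$ and $s_1$ is contracted to a point of $Y$. If the marked component of the general member is contracted, then $\psi\cdot T\geq 0$, because the cotangent line classes on $\overline{M}_{0,m}$ are nef. Otherwise, some function vanishing at that point pulls back to a function of finite order $w\geq 1$ along $s_1$. Its leading term is a non-zero section of $\psi^w|_T$, so again $\psi\cdot T\geq 0$.

Assume that $T$ dominates $\PP^1$. By $(\star)$, its general member belongs to $M$. This member is not $\ell$, since otherwise $T$ would map to $\rho$. As $\ell$ is unramified, the ideals of its branches pull back to an ideal on the formal neighbourhood of $s_1$. This ideal is non-zero, and it has some order $w\geq1$ along $s_1$. Taking leading terms gives a non-zero map
\[
N^\vee|_T\to\psi^{w}|_T.
\]
Since $N^\vee\simeq\MO(-1)^{\oplus(n-1)}$, we get $w\,\psi\cdot T\geq-\Phi\cdot T$. Hence $(\psi+\Phi)\cdot T\geq0$.

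\begin{step}\label{s-vanish}
$L^{n-1}\cdot\Phi=0$.
\end{step}

Let $W\to V$ be the family of curves, with evaluation map $\mu:W\to Y$. Take $y\in Y^\circ\setminus\ell$, and let $T$ be the normalisation of a curve in $\mu^{-1}(y)$. By $(\star)$, all the members parametrised by $T$ belong to $M$. None of them is $\ell$, so $E\cdot T=0$. The section contracted to $y$ is disjoint from the marked section, so Lemma \ref{l-ruled} gives $\psi\cdot T=-\Phi\cdot T$. Therefore
\begin{equation}\label{e-trivial}
L\cdot T=0.
\end{equation}

Let $b\in V$ be general, with fibre $W_b\simeq\PP^1$ and image $\ell_b\subset Y_{\rm sm}$. Near a general point of $W_b$, the set $\mu^{-1}(\ell_b)$ is defined by $n-1$ equations in the $(n+1)$-fold $W$. Hence there is a surface $S$ with $W_b\subset S\subset\mu^{-1}(\ell_b)$.

The pullback of $L$ has degree zero on $W_b$, and also on a general fibre of $S\to\ell_b$ by \eqref{e-trivial}. On a resolution of $S$, the sum of a curve over $W_b$ and a large multiple of this fibre is big. As $L$ is nef, its pullback to $S$ is numerically trivial.

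The image of $S$ in $V$ is a surface. Indeed, otherwise it would be a curve through $b$ whose general member is $\ell_b$. This is impossible, because $V\to V_0$ is quasi-finite at $b$ and $\ell_b\cap\ell$ is finite.

Thus a general point of $V$ lies on a surface on which $L$ is numerically trivial. A general very ample divisor $A$ on $V$ is then covered by $L$-trivial curves. Hence the nef divisor $L|_A$ is not big, that is, $L^{n-1}\cdot A=0$. Since $\Phi$ and $mA-\Phi$ are nef for $m\gg0$, we obtain $L^{n-1}\cdot\Phi=0$.

\begin{step}
The assertion of Proposition \ref{p-tangent} holds.
\end{step}

The section $\rho$ lies in the smooth locus of $V_0\to\PP^1$. Hence the general fibre of this morphism is irreducible and generically reduced, and its support is $P$. Over a dense open subset of $\PP^1$, the morphism $V\to V_0$ is proper of some degree $\kappa\geq 1$ and factors through the blowup along $\rho$. Step \ref{s-vanish} gives
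\[
0=L^{n-1}\cdot\Phi=\kappa\,\big((\psi|_P)^{n-1}-1\big).
\]
Thus $(\psi|_P)^{n-1}=1$.

The line bundle $\psi|_P$ is ample by Lemma \ref{l-cone}(2). The point $\rho(t)$ is an isolated common zero of its sections $z_1,\dots,z_{n-1}$, and it contributes $1$ to $(\psi|_P)^{n-1}$. Any other connected component of the common zero locus would contribute a positive amount \cite[Theorem 12.2]{Ful98}. Hence $\rho(t)$ is the only common zero.

The tangent map does not vanish at $\rho(t)$, as $\ell$ is unramified. It therefore vanishes nowhere on $P$, and defines a morphism $P\to\PP^{n-1}$ under which $\MO(1)$ pulls back to $\psi|_P$. This morphism is finite of degree one, and hence is an isomorphism.
\end{proof}

\subsection{The structure theorem}

\begin{prop}\label{p-quotient}
We use Notation \ref{n-standard}. Then there is a finite Galois morphism $f:\PP^n\to Y$, \'etale over $Y_{\rm sm}$, which maps a general line birationally onto a general member of $M$.
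\end{prop}

\begin{proof}
Take $P\simeq\PP^{n-1}$ as in Proposition \ref{p-tangent}. The section $\Delta$ of $\Sigma_P\to P$ has conormal bundle $\MO(1)$. As $H^1(\PP^{n-1},\MO(1))=0$, the variety $\Sigma_P$ is the blowup of $\PP^n$ at a point $o$. The evaluation map contracts $\Delta$, so it descends to a non-constant, hence finite, morphism $f:\PP^n\to Y$.

The lines through $o$ are the members parametrised by $P$. They are unramified at the marked point, so $df$ is injective at $o$. One of these lines is $\ell$. Along it, $\det df$ is a section of a line bundle of degree $-K_Y\cdot\ell-(n+1)=0$, and so it vanishes nowhere. Since every divisor on $\PP^n$ meets this line, $f$ is \'etale over $Y_{\rm sm}$.

The complement of $f^{-1}(Y_{\rm sm})$ has codimension at least two, so $f^{-1}(Y_{\rm sm})$ is simply connected. Thus $f$ is Galois. The lines which map birationally give an irreducible subset of $R(Y)$ of dimension $2n-2$ through the smooth point $[\ell]$. This subset is dense in $M$.
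\end{proof}

\begin{thm}\label{t-main}
Let $M$ be a minimal doubly dominant family on a normal projective variety $X$ of dimension $n$. Then there is a finite morphism $\varphi:\PP^n\to X$ which maps a general line birationally onto a general member of $M$ and has the following properties.
\begin{enumerate}
\item $\varphi$ factors as $\PP^n\to\PP^n/G\to X$, where $G$ is a finite group acting freely in codimension one and the second morphism is a universal homeomorphism.
\item $\varphi$ also factors as $\PP^n\xrightarrow{\varphi'}X'\to X$, where $X'$ is normal, $\varphi'$ is purely inseparable, and $X'\to X$ is \'etale in codimension one.
\item If $X$ is smooth or $M$ is unsplit, then $G$ is trivial and $X'=X$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $Y\to X$ as in Proposition \ref{p-cover}. By Propositions \ref{p-standard} and \ref{p-quotient}, we have $Y=\PP^n/G$, which proves (1).

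By the topological invariance of the \'etale site, the $G$-cover of $Y_{\rm sm}$ descends to the image of $Y_{\rm sm}$ in $X$. Let $X'$ be the normalisation of $X$ in the function field of the descended cover. This proves (2), and $\varphi'$ is $G$-equivariant.

If $X$ is smooth, then $X'\to X$ is \'etale by purity, so $G$ acts freely on $X'$. Every element of $G$ has a fixed point on $\PP^n$, and hence on $X'$. Thus $G$ is trivial.

If $M$ is unsplit, then the restriction of $\varphi$ to any line lies in the closure of $M$, which is $M$. Hence it is birational. A non-scalar matrix has a two-dimensional invariant subspace on which it is non-scalar. A non-trivial element of $G$ would therefore act non-trivially on some line, which is impossible.
\end{proof}

\section{Canonical divisors}

It remains to study the purely inseparable morphism $\varphi'$. We prove Theorem \ref{intro-numerical} in Subsection \ref{ss-degree} and give its applications in Subsection \ref{ss-applications}.

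\subsection{Inseparable lines}

Let $\varphi':\PP^n\to X'$ be a finite purely inseparable surjection onto a normal variety. We call a line $\lambda$ \emph{inseparable} if the differential of $\varphi'|_\lambda$ vanishes. In that case, $p$ divides the degree of $\lambda\to\varphi'(\lambda)$. Let $\MF\subset T_{\PP^n}$ be the foliation consisting of the derivations which annihilate $K(X')$. It is a reflexive sheaf. Let $\mathrm{Gr}$ be the Grassmannian of lines in $\PP^n$.

A vector $v\in k^{n+1}\setminus\{0\}$ defines a constant vector field $\partial_v\in H^0(T_{\PP^n}(-1))$. By the Euler sequence, these are all the non-zero sections of $T_{\PP^n}(-1)|_\lambda$ for any line $\lambda$. We say that $\lambda$ is \emph{special} if some $\partial_v$ annihilates $\MO_{X'}$ at every point of $\lambda$. This is a closed condition on the pair $(\lambda,[v])$, and hence on $\lambda$. If $\MF$ is locally free along $\lambda$, is a subbundle at its generic point, and has a summand of positive degree on it, then $\lambda$ is special.

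\begin{lem}\label{l-special}
Let $J\subset\mathrm{Gr}$ be a closed set of special lines which cover $\PP^n$. Then $J$ contains an inseparable line.
\end{lem}

\begin{proof}
Consider the triples $(x,\lambda,[v])$ such that $x\in\lambda\in J$ and $\partial_v$ annihilates $\MO_{X'}$ along $\lambda$. Their image under $(x,[v])$ is a closed subset of $\PP^n\times\PP^n$ of dimension at least $n$, so it meets the diagonal. Hence there is such a triple with $[v]\in\lambda$. Then $\partial_v$ is tangent to $\lambda$, and $\lambda$ is inseparable.
\end{proof}

\begin{prop}\label{p-inseparable}
If $\MF\neq0$ and $\MF$ is trivial on a general line, then there is an inseparable line.
\end{prop}

\begin{proof}
The sheaf $\MF$ is locally free outside codimension three and is a subbundle outside codimension two. Hence, for all lines outside a subset of codimension two in $\mathrm{Gr}$, it is locally free along the line and is a subbundle at its generic point. If $\MF$ is non-trivial on such a line, then the line is special, because $\deg\MF=0$.

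The lines parametrised by a divisor in $\mathrm{Gr}$ cover $\PP^n$. By Lemma \ref{l-special}, we may therefore assume that $\MF$ is trivial on all lines outside a subset of codimension two.

Blow up a general point of $\PP^n$ to obtain a $\PP^1$-bundle over $\PP^{n-1}$. Outside a subset of codimension two in the base, the pullback of $\MF$ is trivial on the fibres, and so it comes from the base. Restriction to the exceptional divisor shows that it is trivial there. By reflexivity, $\MF$ is trivial on $\PP^n$.

A non-zero section of $\MF$ is the vector field of a non-scalar matrix. Take a two-dimensional invariant subspace on which the matrix is non-scalar. The vector field is non-zero along the corresponding line and tangent to it, so this line is inseparable.
\end{proof}

\subsection{The anticanonical degree}\label{ss-degree}

\begin{thm}\label{t-numerical}
In the situation of Theorem \ref{t-main}, a general member $\ell$ of $M$ satisfies $-K_X\cdot\ell=n+1-(p-1)\delta$ for some integer $\delta\geq0$. If $\delta=0$ and one of the conditions {\rm (a)--(c)} of Theorem \ref{intro-numerical} holds, then $\varphi$ is an isomorphism.
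\end{thm}

\begin{proof}
Set $X_0:=\PP^n$ and $X_{i+1}:=X_i/\MF_i$, where $\MF_i$ is the foliation of derivations annihilating $K(X')$. We have $\MF_0=\MF$, and $X_m=X'$ for a least integer $m\geq0$. A general line $\lambda$ maps into the locus where each $X_i$ is smooth, each $\MF_i$ is a subbundle, and $X'\to X$ is \'etale. By \eqref{e-foliation},
\[
-K_X\cdot\ell=n+1+(p-1)\sum_{i<m}\deg(\MF_i|_\lambda).
\]
Set $\delta:=-\sum_{i<m}\deg(\MF_i|_\lambda)$.

We claim that no $\MF_i|_\lambda$ has a summand of positive degree. If $\MF_0|_\lambda$ had one, then all lines would be special. By Lemma \ref{l-special}, there would be an inseparable line through a general point, contradicting $(\star)$. Next, $\MF_i$ is the whole kernel of the differential of $X_i\to X'$. Hence the pullback of $\MF_{i+1}$ meets the image of $T_{X_i}$ trivially, and it injects into $F^*\MF_i$ by \eqref{e-foliation}. The claim follows by induction. In particular, $\delta\geq0$.

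Assume now that $\delta=0$ and that one of (a)--(c) holds. Then $X'=X$ by Theorem \ref{t-main}(3), and every $\MF_i|_\lambda$ is trivial. Suppose that $m\geq1$. By Proposition \ref{p-inseparable}, there is an inseparable line.

In case (a), this is impossible, because $\varphi$ is birational on every line. In case (b), the degree $n+1$ of $-\varphi^*K_X$ on this line is divisible by $p$, which is a contradiction.

In case (c), consider the last step. By \eqref{e-foliation}, $\varphi^*T_X$ has a quotient of degree zero and of rank $j\geq1$ outside a subset of codimension two. Taking determinants, we get a non-zero section of $\varphi^*\Omega_X^j$. Some power $F^r$ of the Frobenius morphism of $X$ factors through $\varphi$, so $(F^r)^*\Omega^j_X$ has a non-zero section. This section vanishes on every very free rational curve. Such curves cover a dense subset of $X$, which is a contradiction.
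\end{proof}

\subsection{Applications}\label{ss-applications}

\begin{proof}[Proof of Corollary \ref{intro-cor}]
For (1), take a family $M$ with dominant evaluation map whose degree with respect to an ample divisor is as small as possible. The finitely many families of smaller degree miss a dense open subset $X^\circ$. Hence $(\star)$ holds, and $M$ is minimal. As $\dim M\geq2n-2$, Lemma \ref{l-cone}(1) shows that $M$ is doubly dominant. Theorems \ref{t-main} and \ref{t-numerical} now apply, and the bound on the degree forces $\delta=0$.

For (2), the inequalities $n+1-(p-1)\delta>0$ and $p-1\geq n+1$ give $\delta=0$. Thus condition (b) applies.

For (3), take a family $M$ containing a rational curve of least degree in the ray. It is unsplit because the ray is extremal, and $\dim U\geq 2n-1$. By Lemma \ref{l-cone}(1), all the fibres of $\ev$ have dimension at most $n-1$. Hence $\ev$ is surjective and $M$ is doubly dominant. Again $\delta=0$, and condition (a) applies.
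\end{proof}

The inequality in the next corollary is that of Ionescu and Wi\'sniewski (see \cite[IV.2.6]{Kol96}). In characteristic zero, its equality case follows from \cite{CMSB02}.

\begin{cor}\label{c-fibres}
Let $f:X\to Z$ be a morphism from a smooth projective variety of dimension $n$ to a projective variety. Let $C$ be a rational curve contracted by $f$, of least degree among such curves with respect to an ample divisor. Let $M$ be a family containing $C$. Set $E:=\ev(U)$ and $d:=\dim E-\dim f(E)$. Then
\[
\dim E+d\geq n-K_X\cdot C-1.
\]
If equality holds, then the normalisation of every irreducible component of a general fibre of $E\to f(E)$ is the image of $\PP^d$ under a finite universal homeomorphism.
\end{cor}

\begin{proof}
The family $M$ is unsplit, and $\dim U\geq n-K_X\cdot C-2$. By Lemma \ref{l-cone}(1), the members through $x\in E$ sweep out a set of dimension at least $n-K_X\cdot C-1-\dim E$. This set lies in the fibre of $E\to f(E)$ through $x$, which gives the inequality.

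Assume that equality holds, and let $B$ be a component of a general fibre. The members through a general point of $B$ then sweep out $B$. Their lifts to the normalisation of $B$ lie in finitely many families, so one of these families is doubly dominant. It is unsplit by the minimality of the degree, and Theorem \ref{t-main} applies.
\end{proof}

We finish by showing that inseparable morphisms do occur in Theorem \ref{intro-main}.

\begin{ex}\label{e-example}
Fix $p$ and $n\geq2$. Let $d$ be a multiple of $p$ such that
\[
d-d/p>2n-2\qquad\text{and}\qquad(p-1)(d-n-1)>n+1.
\]
Let $h$ be a general form of degree $d$ on $\PP^n$. It takes $d-d/p$ linear conditions for the restriction of $h$ to a given line to be a $p$-th power. Hence no such line exists.

The section $dh\in H^0(\Omega^1_{\PP^n}(d))$ has only isolated zeros. Its kernel $\MF\subset T_{\PP^n}$ is a foliation of degree $n+1-d$. Let $\varphi:\PP^n\to X:=\PP^n/\MF$ be the quotient. The functions $h/x_i^d$ are regular on the standard charts of $X$, so no line is inseparable. Thus $\varphi$ maps every line birationally.

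The images of the lines form a whole component of $R(X)$. To see this, let $\MG$ be the foliation on $X$ with field of constants $K(\PP^n)^p$. By \eqref{e-foliation}, we have $\varphi^*(T_X/\MG)\simeq F^*\MF$ along a general line. This bundle has no summand of positive degree by Lemma \ref{l-special}. By semicontinuity, every nearby rational curve $\ell'$ in $X$ satisfies $\operatorname{Hom}(T_{\PP^1},\ell'^*(T_X/\MG))=0$. Hence $\ell'$ is tangent to $\MG$. As in Lemma \ref{l-lift}, it lifts to $\PP^n$, and the lift has degree one.

Thus $X$ is a normal projective variety with an unsplit doubly dominant family. By \eqref{e-foliation}, a general member satisfies
\[
K_X\cdot\ell=(p-1)(d-n-1)-(n+1)>0,
\]
so $X\not\simeq\PP^n$.
\end{ex}

\end{document}
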